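\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{ntheorem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\FP}{{\rm FP}}
\newcommand{\Mat}{{\rm Mat}}
\newcommand{\del}{\partial}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\newtheorem{main}{Theorem}
\newtheorem{question}[main]{Question}
\newtheorem{prop}[main]{Proposition}
\newtheorem{lemma}[main]{Lemma}
\newtheorem{cor}[main]{Corollary}
\theorembodyfont{\upshape}
\newtheorem{rem}[main]{Remark}

\title{Cubulated hyperbolic manifolds virtually fiber over the integers below the middle dimension}
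\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the fundamental group of every closed cubulated hyperbolic $n$-manifold virtually maps onto $\Z$ with kernel of type $\FP_{\lfloor n/2\rfloor-1}$ over the integers. No arithmeticity is assumed, and the range is optimal for even $n$. The proof rests on an integral version of the fibering theorems of Kielak and Fisher.
\end{abstract}

\section{Introduction}

Our main result is the following.

\begin{main}\label{thm:main}
Let $M$ be a closed hyperbolic manifold of dimension $n\ge4$ with cubulated fundamental group, and let $k=\lfloor n/2\rfloor$. There are a finite index subgroup $G<\pi_1(M)$ and a surjective homomorphism $\chi\colon G\to\Z$ such that:
\begin{enumerate}
\item $\ker(\chi)$ is of type $\FP_{k-1}(\Z)$;
\item if $n=2k$, then $\ker(\chi)$ is not of type $\FP_k(\Q)$;
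\item if $n=2k+1$, then $\ker(\chi)$ is of type $\FP_\infty(\F)$ for every field $\F$;
\item the integral Novikov homology of $G$ with respect to $\pm\chi$ vanishes outside degree $k$.
\end{enumerate}
\end{main}

Here \emph{cubulated} means acting properly and cocompactly on a ${\rm CAT}(0)$ cube complex. For hyperbolic groups this is equivalent to being virtually compact special~\cite{agol13}. The theorem therefore covers uniform arithmetic lattices of the simplest type~\cite{bhw} and, by~\cite{wise}, the closed non-arithmetic hybrids of Gromov and Piatetski-Shapiro. We first place the result in context.

Brady~\cite{brady} found a finitely presented subgroup of a hyperbolic group that is not of type $\mathscr F_3$, and asked for higher analogues. Llosa Isenrich, Martelli and Py~\cite{limp} obtained subgroups of type $\mathscr F_3$ and not $\mathscr F_4$ from a lattice in ${\rm PO}(8,1)$. Llosa Isenrich and Py~\cite{lip} then answered Brady's question in all degrees, using complex hyperbolic lattices. The paper~\cite{limp} suggests the following question about real hyperbolic lattices.

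\begin{question}\label{q}
Does a lattice in ${\rm PO}(2k,1)$ virtually map onto $\Z$ with kernel of type $\mathscr F_{k-1}$?
\end{question}

In odd dimensions the corresponding problem is the virtual fibering conjecture~\cite[Conjecture 4.8]{kielaksurvey}. It holds in dimension $3$~\cite{agol08,agol13,wise}, and fibered cusped examples are known in dimensions $5$ and $7$~\cite{imm,guo}.

The general results in the literature have coefficients in a field. Kielak~\cite{kielak} and Fisher~\cite{fisher} showed that, for a RFRS group, the vanishing of $\ell^2$-Betti numbers over $\F$ up to degree $m$ yields a virtual kernel of type $\FP_m(\F)$. This gives type $\FP_{k-1}(\Q)$ for closed cubulated hyperbolic manifolds, as observed in~\cite{limp}. Fisher, Italiano and Kielak~\cite{fik} treat all fields at once, and Chen~\cite{chen} recently proved the required vanishing in positive characteristic. Two steps remain, as explained in~\cite[Remark 1.4]{chen}: passing to integer coefficients, and proving finite presentability.

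Theorem~\ref{thm:main} carries out the first step in every degree below the middle, and so settles the homological form of Question~\ref{q} for all uniform cubulated lattices. It falls short of the full problems in two ways. We do not prove finite presentability. In odd dimensions we do not show that the middle Novikov homology vanishes, so we do not obtain a fibration.

We now describe the method. A \emph{tower} for a finitely generated group $G$ consists of normal subgroups
\[
G=G_0\ge G_1\ge\cdots\qquad\text{and}\qquad K_0\ge K_1\ge\cdots
\]
such that the $G_i$ have finite index and trivial intersection, $K_i\le G_{i+1}$, and $A_i=G_i/K_i$ is free abelian. A group has a tower if and only if it is RFRS. We view $V_i={\rm Hom}(A_i,\R)$ as a space of characters of $G_i$. Restriction embeds $V_i$ in $V_{i+1}$.

\begin{main}\label{thm:alg}
Let $G$ be a nontrivial group of type $\FP_\infty$ with a tower, and let $m\ge0$. Assume that for all $j\le m$:
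\begin{enumerate}
\item $b_j^{(2)}(G;\F)=0$ for every prime field $\F$;
\item $b_j^{(2)}(\ker(\varphi);\Q)=0$ for every $i$ and every nonzero rational $\varphi\in V_i$.
\end{enumerate}
Then for some $i$ there is a nonzero rational $\chi\in V_i$ whose kernel is of type $\FP_m(\Z)$.
\end{main}

The polynomial $2-t$ explains the second hypothesis. It is invertible in $\F((t))$ for every field $\F$, but not in $\Z((t))$. This failure is recorded by the module $\Z[t^{\pm1}]/(2-t)=\Z[1/2]$, which has positive rank. When no such rank is present, we show that a cycle can be divided by arbitrarily high powers of a prime while its height changes by a bounded amount. This absorbs the denominators of a rational contraction.

The geometric part of the proof verifies the second hypothesis.

\begin{main}\label{thm:geo}
Let $M$ and $k$ be as in Theorem~\ref{thm:main}. Some finite index subgroup of $\pi_1(M)$ has a tower such that $b_j^{(2)}(\ker(\varphi);\Q)=0$ for all $j\le k-1$ and all nonzero rational $\varphi\in V_i$, $i\ge0$.
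\end{main}

In this tower the spaces $V_i$ are spanned by classes dual to hyperplanes, and they may be smaller than $H^1(G_i;\R)$. We therefore need Kielak's theorem for an arbitrary tower, and we also need it for matrices with infinite entries. We prove such a version in Section~\ref{sec:nov}, adapting the ideas of~\cite{kielak}; see also~\cite{os}. Theorem~\ref{thm:alg} is proved in Section~\ref{sec:int}, Theorem~\ref{thm:geo} in Section~\ref{sec:walls}, and Theorem~\ref{thm:main} in Section~\ref{sec:end}.

\section{Novikov rings along a tower}\label{sec:nov}

Throughout Sections~\ref{sec:nov} and~\ref{sec:int}, $G$ is a nontrivial finitely generated group with a tower. Each $G_i$ inherits a tower. Modules are left modules, and matrices act on row vectors.

\subsection{Division rings and directions}

For every field $\F$, the ring $\F G$ embeds in a unique Hughes-free division ring $\D_\F(G)$~\cite{jaikin}. For $H\le G$, let $\D_\F(H)$ be the division subring generated by $\F H$. We use the following standard facts~\cite{graeter,jaikin}.
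\begin{itemize}
\item If $K\trianglelefteq H$, then $\D_\F(K)$ and $H$ generate a crossed product $\D_\F(K)*H/K$. If $H/K$ is finite, this is $\D_\F(H)$.
\item If $H/K$ is free abelian of finite rank, the crossed product is a Noetherian domain with division ring of fractions $\D_\F(H)$. Any ordering of $H/K$ then embeds $\D_\F(H)$ in the ring of Malcev--Neumann series with coefficients in $\D_\F(K)$.
\item Finitely many elements of $\D_\F(H)$ are always entries of the inverse of one square matrix over $\F H$~\cite{cohn}.
\end{itemize}
One sets $b_j^{(2)}(H;\F)=\dim H_j(H;\D_\F(H))$. For torsion-free compact special groups, dimensions over $\D_\Q$ agree with von Neumann dimensions~\cite{schreve}.

Let $|\cdot|$ be a word length, $R$ a commutative ring and $\psi$ a real character. We write $\Lambda_R(G,\psi)$ for the ring of series $\sum x_gg$, with $x_g\in R$, whose support lies in
\[
\{g:\ \psi(g)\ge |g|/C-C\}
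\]
for some $C>0$. This is a subring of the Novikov ring $\widehat{RG}^{\psi}$. Its advantage is that membership is an open condition on $\psi$.

A \emph{direction} is a pair $(i,\psi)$ with $\psi\in V_i$ nonzero and rational. Let $d_i=[G:G_i]$, and choose representatives $u_a$ of the cosets of $G_i$. A series $x$ on $G$ \emph{restricts} to the matrix $(x^{ab})$ of series on $G_i$ defined by $u_ax=\sum_bx^{ab}u_b$. In this way $RG$ becomes a subring of
\[
\M_R(i,\psi)=\Mat_{d_i}\big(\Lambda_R(G_i,\psi)\big).
\]
Let $i'\ge i$, and let $\psi'\in V_{i'}$ be close enough to $\psi$. Then any given finite subset of $\M_R(i,\psi)$ restricts into $\M_R(i',\psi')$, and all relations between its elements are preserved. We call such a direction $(i',\psi')$ a \emph{refinement} of $(i,\psi)$. Refinements are always taken close enough to keep the finitely many elements constructed so far, for both $\psi$ and $-\psi$.

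\subsection{Expanding rational expressions}

\begin{prop}\label{prop:exp}
Let $\psi\in V_0$ map $G$ onto $\Z$, with kernel $N$, and let $\widehat\D=\D_\F(N)((t))$ be the associated skew Laurent series field. There is a division ring $\T$, with $\Lambda_\F(G,\psi)\subset\T\subset\widehat\D$, that has the following property.

For every finite $S\subset\T$ there is an index $i$ such that, for some rational $\psi'\in V_i$ arbitrarily close to $\psi$, the ring generated by $\F G$ and $S$ has a homomorphism to $\M_\F(i,\psi')$. This homomorphism is the restriction map on $\F G$ and on $S\cap\Lambda_\F(G,\psi)$.
\end{prop}

\pf We drop $\F$ from the notation. After inserting the pair $(G,N)$ at the start of the tower, we may assume $K_0=N$. Put $\varphi_0=\psi$, and for $i\ge1$ choose $\varphi_i\in V_i$ injective on $A_i$. Choose functions $f_i\colon G\to\R$ with $f_i(kv)=\varphi_i(k)+f_i(v)$ for $k\in G_i$. Let $|g|_i$ be the word length of $g$ in $G/K_i$, and put $|g|_{-1}=0$. Then $|f_i(ug)-f_i(u)|=O(|g|_i)$, uniformly in $u$.

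\medskip\noindent{\it Step 1: components.} For a coset $b=K_iv$ write $\D_b=\D(K_i)v$. An element $x\in\widehat\D$ is a series of components $x_b\in\D_b$, with $b\in G/K_0$.

Let $c=K_{i-1}v$ and $y=y'v\in\D_c$. Expand $y'$ using the ordering $\varphi_i$ of $K_{i-1}/K_i\le A_i$, and multiply by $v$. This gives components $y_b\in\D_b$, for $b\in G/K_i$ contained in $c$, which do not depend on $v$. By iteration, every $x\in\widehat\D$ has components of every level $i$.

Conjugation by $G_i$ preserves $\varphi_0,\dots,\varphi_i$. Hence left multiplication by $G_i$, and in particular by $K_{i-1}$, commutes with taking components of level at most $i$. Write the level $i$ components of $x$ as $x_a=\xi_av_a$, with $\xi_a\in\D(K_i)$ and $v_a\in a$. Then
\[
(xy)_b=\sum_a\xi_a\,(v_ay)_b,
\]
and the sum is finite. This is clear at level $0$, and it passes to the next level by expanding both factors of each term.

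If all components of $x$ of some level $n$ lie in $\F G$, we denote their formal sum by $E(x)=\sum_vE(x)_v\,v$. Whenever the right-hand side is defined at a common level, the formula above gives
\begin{equation}\label{eq:prod}
E(xy)=\sum_vE(x)_v\,E(vy).
\end{equation}

\noindent{\it Step 2: tame elements.} Say that $x$ is \emph{tame on} $U\subset G$, at level $n$, if there is a constant $C$ with the following property. For every $u\in U$, the level $n$ components of $ux$ lie in $\F G$, and every element $ug$ of the support of $E(ux)$ satisfies
\begin{equation}\label{eq:tame}
f_i(ug)-f_i(u)\ge\frac{|g|_i}{C}-C(1+|g|_{i-1})\quad(0\le i\le n),\qquad |g|\le C(1+|g|_n).
\end{equation}
Tameness at level $n$ implies tameness at all higher levels. Let $\T$ be the set of elements that are tame on $G$. It contains $\Lambda(G,\psi)$ and is closed under sums.

Consider a chain $u_s=u_{s-1}g_s$, $1\le s\le l$, whose steps all satisfy~\eqref{eq:tame}. Put $g=g_1\cdots g_l$ and $S_i=\sum_s(1+|g_s|_i)$, so that $S_{-1}=l$ and $S_i-l\ge|g|_i$. Adding the inequalities gives
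\[
f_i(u_0g)-f_i(u_0)\ge (S_i-l)/C-CS_{i-1},\qquad |g|\le CS_n.
\]
The left side of the first inequality is $O(|g|_i)$. We deduce:

\smallskip
$(*)$ \ if $S_{i-1}=O(1+|g|_{i-1})$, then $S_i=O(1+|g|_i)$, and $(u_0,g)$ satisfies the $i$-th inequality in~\eqref{eq:tame} with a new uniform constant.
\smallskip

For $l=2$ we can start this induction at $i=0$. Together with~\eqref{eq:prod}, it shows that $\T$ is a ring. In the same way, the elements of $\D(K_{j-1})$ that are tame on a given coset $U$ of $G_j$ form a ring, because $UK_{j-1}=U$.

\medskip\noindent{\it Step 3: inverses.} We claim that if $0\ne x\in\D(K_{j-1})$ is tame on a coset $U$ of $G_j$, then so is $x^{-1}$. For $j=0$, read $\widehat\D$ in place of $\D(K_{-1})$.

The character $\varphi_j^U(g)=\varphi_j(ugu^{-1})$ does not depend on $u\in U$. Expand $x$ with respect to it, and let $\xi\tau$ be the lowest term, with $\xi\in\D(K_j)$ and $\tau\in G$. The series $E(u\xi\tau)$ is the part of $E(ux)$ lying in one coset of $K_j$. So $\xi$ is tame on $U$, at the same level as $x$.

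Suppose that $\xi^{-1}$ is tame on $U$. Then so is $y=1-(\xi\tau)^{-1}x$, and all terms of $y$ have positive $\varphi_j^U$-value. Since $|g|_{j-1}=0$ for these terms, and balls in $G/K_j$ are finite, \eqref{eq:tame} improves to
\[
f_j(ug)-f_j(u)\ge\delta(1+|g|_j)
\]
for some $\delta>0$. For a chain of any length made of such steps we get $f_j(u_0g)-f_j(u_0)\ge\delta S_j$. This gives the $j$-th inequality in~\eqref{eq:tame} and shows that $S_j=O(|g|_j)$. The earlier inequalities are trivial, and the later ones follow from $(*)$. Thus $(1-y)^{-1}=\sum_ly^l$ is tame on $U$, and so is $x^{-1}=(1-y)^{-1}(\xi\tau)^{-1}$.

We have reduced the claim for $x$ to the claim for $\xi$ on the finitely many cosets of $G_{j+1}$ in $U$. If $x$ is tame at level $n$, repeating this until $j=n+1$ leaves finitely many elements of $\F G$. Choose $J$ so that the support of each of them injects in $G/K_J$. Continuing until $j>J$ leaves only scalar multiples of group elements, for which the claim is obvious. Hence $\T$ is a division ring.

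\medskip\noindent{\it Step 4: choosing $\psi'$.} Take $n$ and $C$ that work for all elements of $S$. Put $\psi'=\sum_{i\le n}\varepsilon_i\varphi_i$, where $\varepsilon_0=1$ and $0<\varepsilon_{i+1}\le\varepsilon_i/C^2$. This character can be taken arbitrarily close to $\psi$.

Add the inequalities~\eqref{eq:tame} with weights $\varepsilon_i$. This shows that, for $x\in S$, the series $x^{ab}$ defined by $E(u_ax)=\sum_bx^{ab}u_b$ lie in $\Lambda(G_n,\psi')$. We have $E(kux)=kE(ux)$ for $k\in G_n$. So~\eqref{eq:prod} shows that $x\mapsto(x^{ab})$ is a homomorphism on the ring generated by $\F G$ and $S$. Finally, perturb $\psi'$ to make it rational.
\qed

The division ring $\T$ contains $\D_\F(G)$. Applying the proposition to $G_i$ and to the entries of the restriction $\D_\F(G)\to\Mat_{d_i}(\D_\F(G_i))$, we obtain the following.

\begin{cor}\label{cor:exp}
Let $S\subset\D_\F(G)$ be finite. Every direction has a refinement $(i,\psi)$ such that the inclusion $\F G\to\M_\F(i,\psi)$ extends to the ring generated by $\F G$ and $S$.
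\end{cor}

\section{From fields to the integers}\label{sec:int}

\subsection{Inverting a matrix $p$-adically}

Corollary~\ref{cor:exp} with $\F=\Q$ produces series with unbounded denominators. The next lemma gives a second expansion, in which the denominators at one prime are bounded. For a direction $(i,\psi)$ and a prime $p$, put
\[
L_p=\Big(\varprojlim_E\M_{\Z/p^E}(i,\psi)\Big)[1/p].
\]

\begin{lemma}\label{lem:padic}
Let $X$ be a square matrix over $\Z G$ that is invertible over $\D_\Q(G)$. Fix finitely many noncommutative polynomial identities, with coefficients in $\Z G$, that are satisfied by the entries of $X^{-1}$. Every direction has a refinement for which $X$ is invertible over $L_p$ and these identities hold over $L_p$. The same is then true for all close enough further refinements.
\end{lemma}

\pf By Corollary~\ref{cor:exp} we may assume that $X$ is invertible over $\M_\Q(i,\psi)$, and that the identities hold there.

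\medskip\noindent{\it Elementary divisors.} For any direction, the map $G_i\to A_i$ induces a homomorphism from $\Lambda_R(G_i,\psi)$ to the commutative ring $\Lambda_R(A_i,\psi)$. We denote it by a bar. The matrix $\overline X$ has entries in $\Z[A_i]$, and its determinant is nonzero. Let $p^{e_1},p^{e_2},\dots$ be its elementary divisors over the discrete valuation ring $O=\Z[A_i]_{(p)}$. They have two properties, at every level $i$ that we consider.

First, $\sum_ae_a\le c\,d_i$, where $c$ depends only on $X$. Indeed, $p^{\sum e_a}$ divides every coefficient of $\det\overline X$. These coefficients are bounded by the product of the $\ell^1$-norms of the rows, which is at most exponential in $d_i$.

Second, for every $l\ge0$ the number of $a$ with $e_a>l$ is a multiple of $d_i$. To see this, note that $Q=G/K_i$ is poly-$\Z$, so $\F_pQ$ is a domain. Hence $\F_p(A_i)*Q/A_i$ is a division ring, of dimension $d_i$ over the field $\F_p(A_i)$. Let $P$ be the cokernel of $\overline X$ over $O$. Then $p^lP/p^{l+1}P$ is a vector space over this division ring, and its dimension over $\F_p(A_i)$ is the number in question.

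\medskip\noindent{\it Dividing rows by $p$.} Put $X_0=X$, and suppose that a square matrix $X_l$ over $\Lambda_\Z(G_i,\psi)$ has been constructed. Reduce it modulo $p$, and perform Gaussian elimination in the division ring given by Proposition~\ref{prop:exp} for $G_i$. After a refinement, we obtain a matrix $E_l$ with integer coefficients, invertible modulo $p$, with the following property. Modulo $p$, the rows of $E_lX_l$ form a right invertible block followed by a zero block. If the zero block is empty, we stop. Otherwise we define $X_{l+1}$ by dividing the rows of that block by $p$.

The localization of $\Lambda_\Z(A_i,\psi)$ at $(p)$ is a discrete valuation ring with uniformizer $p$, and it contains $O$. Over it, each $\overline{E_l}$ is invertible. Passing from $\overline{X_l}$ to $\overline{X_{l+1}}$ therefore lowers every positive exponent of an elementary divisor by one. This remains true at all later refinements. So, at the current level, the number of rows divided in step $l$ equals the number of $a$ with $e_a>l$. If this number is nonzero, it is at least $d_i$. The first property then shows that the process stops after at most $c$ divisions.

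The last matrix $X_l$ and all the $E_l$ are invertible modulo $p$, hence over $L_p$. So $X$ is invertible over $L_p$. Only finitely many series were used, so this persists under close refinements.

\medskip\noindent{\it The identities.} Let $y\in L_p$ be the value of one of the given polynomials. The matrix $\overline X$ is invertible over $B=\Z[A_i][1/\det\overline X]$, and $\overline y$ is the image of the value of the polynomial over $B$. That value is zero, because $B$ embeds in $\Lambda_\Q(A_i,\psi)$. Thus $\overline y=0$. The same holds at every deeper level $i'$, keeping the character $\psi$.

Suppose that $y\neq0$. Clear denominators and reduce modulo a large power of $p$, to get a nonzero entry. The terms of lowest $\psi$-value in this entry form a finite set, which injects in $G/K_{i'}$ for large $i'$. Then $\overline y\ne0$ at level $i'$, a contradiction.
\qed

\subsection{Removing denominators}

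Let $C_*$ be a resolution of $\Z$ by finitely generated free $\Z G$-modules, with boundary matrices $\del_j$. A \emph{contraction} over a ring is a family of matrices $h_j$ with
\[
\del_jh_{j-1}+h_j\del_{j+1}=1\qquad(j\le m).
\]
We abbreviate the left side to $\del h+h\del$. A contraction exists if and only if the complex over that ring is exact in degrees at most $m$.

A direction $(i,\chi)$ is \emph{$R$-good} if there is a contraction over $\M_R(i,\chi)$. This property passes to close refinements. We recall the criterion of Bieri, Renz and Sikorav~\cite{br}, in the form given in~\cite[Theorem 5.3]{fisher}. The kernel of a map $\chi$ onto $\Z$ is of type $\FP_m(R)$ if and only if the Novikov homology over $R$ vanishes in degrees at most $m$ for both $\chi$ and $-\chi$. In particular, this holds when $\pm\chi$ are $R$-good.

\begin{prop}\label{prop:div}
Under the hypotheses of Theorem~\ref{thm:alg}, every $\Q$-good direction has arbitrarily close refinements that are $\Z$-good.
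\end{prop}

\pf The hypotheses pass to the subgroups $G_i$. So we may assume that the direction is given by a map $\varphi\in V_0$ onto $\Z$. Let $N$ be its kernel, and choose $t\in G$ with $\varphi(t)=1$. We call the value of $\varphi$ the \emph{height}. We use three homotopies.

\begin{itemize}
\item[(a)] Truncate a contraction over $\Lambda_\Q(G,\varphi)$ and clear denominators. This gives an integer $q\ge1$ and matrices over $\Z G$ with $q=\del H+H\del+\Psi$, where $\Psi$ has positive height.
\item[(b)] Let $p$ be a prime dividing $q$. By the first hypothesis there is a contraction over $\D_{\F_p}(N)((t))$. Truncating it gives $h_p$ over $\D_{\F_p}(N)[t^{\pm1}]$ such that $1-\del h_p-h_p\del$ has positive height.
\item[(c)] By the second hypothesis, $H_j(G;\D_\Q(N)[t^{\pm1}])=H_j(N;\D_\Q(N))=0$ for $j\le m$. So there is a contraction $s$ over $\D_\Q(N)[t^{\pm1}]$.
\end{itemize}
The finitely many coefficients of $h_p$ are entries of the inverse of a matrix over $\F_pN$. Those of $s$ are integer multiples of entries of the inverse of a matrix over $\Z N$. Apply Corollary~\ref{cor:exp} and Lemma~\ref{lem:padic} in turn, for each prime $p\mid q$. We obtain one direction $(i,\psi)$ such that, for all these primes, (b) holds over $\M_{\F_p}(i,\psi)$ and (c) holds over $L_p$.

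Write $\M=\M_\Z(i,\psi)$. Let $\M_e$ consist of the matrices whose $(a,b)$ entry is supported where $\varphi=\varphi(u_a)+e-\varphi(u_b)$. Then $\M_e\M_{e'}\subset\M_{e+e'}$, and an element $g\in G$ lies in $\M_{\varphi(g)}$. We say that elements of $\M_e$ have height $e$.

The projection to $\M_0$ is a map of $\M_0$-bimodules, and it is also defined modulo $p$ and on $L_p$. Consequently the inverse of a matrix of height zero has height zero. The coefficients in (b) and (c) therefore still have height zero.

Let $T$ be the ring of formal sums $\sum_{e\ge e_0}x_e$ with $x_e\in\M_e$. It has no $\Z$-torsion. We claim that $T\otimes_{\Z G}C_*$ is exact in each degree $j\le m$. Let $Z_a$ be the set of $j$-cycles of height at least $a$, and let $B_a$ be the set of boundaries of chains of height at least $a$. There are constants $w$ and $e$ such that, for all $a$, all $p\mid q$ and \emph{all} $E\ge e$,
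\begin{align}
qZ_a&\subset B_{a-w}+Z_{a+1},\label{eq:a}\\
Z_a&\subset B_{a-w}+pZ_{a-w},\label{eq:b}\\
p^eZ_a&\subset B_{a-w}+p^EZ_{a-w}.\label{eq:c}
\end{align}
The first inclusion is (a). The second follows from (b), by summing a geometric series in $T/pT$. For the third, choose $e$ so that $p^es$ has no denominators in $L_p$. Reduce it modulo $p^E$ and lift the result to $T$. This gives $s_E$ with
\[
\del s_E+s_E\del\equiv p^e\pmod{p^E}.
\]
The heights occurring in $s_E$ are among those occurring in $s$, so they are bounded independently of $E$. In~\eqref{eq:b} and~\eqref{eq:c} the remainder is a cycle because $T$ has no $\Z$-torsion.

Apply~\eqref{eq:b} $e$ times and then apply~\eqref{eq:c}. Do this for each prime $p\mid q$ in turn. We obtain a constant $W$, independent of $E$, such that
\[
Z_a\subset B_{a-W}+q^EZ_{a-W}\qquad\text{for all }E.
\]
Take $E=W+1$ and apply~\eqref{eq:a} $E$ times. This gives
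\[
Z_a\subset B_{a-W-w}+Z_{a+1}.
\]
When we iterate this inclusion, the bounding chains have heights tending to infinity, so their sum converges in $T$. This proves the claim.

There is thus a contraction over $T$. Truncating it gives $h$ such that $\Phi=1-\del h-h\del$ has positive height, and the entries of $h$ and $\Phi$ involve finitely many $\M_e$. Put $\chi=\varphi+\varepsilon\psi$, with $\varepsilon>0$ small and rational. Then $h$ is a matrix over $\M_\Z(i,\chi)$. Moreover, every $g$ in the support of an $(a,b)$ entry of $\Phi$ satisfies
\[
\chi(g)+\varphi(u_b)-\varphi(u_a)\ge1+\varepsilon(|g|/C-C)\ge\tfrac12+\varepsilon|g|/C .
\]
So $\sum_l\Phi^l$ converges over $\M_\Z(i,\chi)$. If $z$ is a cycle of degree at most $m$, then so is each $z\Phi^l$, and $z$ is the boundary of $\sum_lz\Phi^lh$. Hence $(i,\chi)$ is $\Z$-good.
\qed

\noindent{\it Proof of Theorem~\ref{thm:alg}.} Start from any direction. There is a contraction over $\D_\Q(G)$, so two applications of Corollary~\ref{cor:exp} give a refinement $\varphi$ with $\pm\varphi$ both $\Q$-good. Proposition~\ref{prop:div} gives a $\Z$-good refinement $\chi'$ of $\varphi$, so close that $-\chi'$ is still $\Q$-good. Apply the proposition to $-\chi'$. This gives a $\Z$-good refinement $-\chi$, so close that $\chi$ is still $\Z$-good. Then $\ker(\chi)$ is of type $\FP_m(\Z)$.
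\qed

Note that $\chi$ was obtained as a refinement of an arbitrary direction. We will use this in Section~\ref{sec:end}.

\section{Hyperplanes and $\ell^2$-Betti numbers of kernels}\label{sec:walls}

In this section we prove Theorem~\ref{thm:geo}, and we write $\D$ for $\D_\Q$. By~\cite{agol13,hw}, after passing to a finite cover we may assume that $M$ is orientable and that $\Gamma=\pi_1(M)$ is the fundamental group of a compact cube complex with a local isometry to a Salvetti complex. In every cover of this complex the hyperplanes are embedded and co-oriented, and they are labelled by generators of a right-angled Artin group. Their stabilizers are quasiconvex. Quasiconvex subgroups of $\Gamma$ are separable~\cite{hw}.

\subsection{The tower of hyperplane classes}

Let $G<\Gamma$ have finite index, and put $G_0=G$. Given $G_i$, let $Y_i$ be the corresponding cover. Each hyperplane $W$ of $Y_i$ defines a class $\chi_W\colon G_i\to\Z$, by algebraic intersection. Let $K_i$ be the common kernel of these classes, and let $G_{i+1}$ be their common kernel modulo $2$. The following lemma is a variant of Agol's argument~\cite{agol08} that right-angled groups are virtually RFRS.

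\begin{lemma}\label{lem:tower}
These subgroups form a tower, and $V_i$ is spanned by the classes $\chi_W$.
\end{lemma}

\pf Only the equality $\bigcap G_i=1$ needs an argument. Suppose that $g\ne1$ lies in every $G_i$. Take a geodesic edge path from a vertex $o$ to $go$ in the universal cover, and let $W_1,\dots,W_\ell$ be the hyperplanes that it crosses, in order. Choose $i$ so that the $G_i$-orbits and the $G_{i+1}$-orbits induce the same partition of these hyperplanes.

The path crosses each $G_i$-orbit an even number of times. So we can choose $a<b$, with $b-a$ minimal, such that $W_b=hW_a$ for some $h\in G_{i+1}$. Let $e_a,e_b$ be the dual edges on the path. They have the same label $s$, and we orient them by this label.

Go along the path from the initial vertex of $e_a$ to that of $e_b$. Then go along one side of $W_b$ to the initial vertex of $he_a$. The result projects to a loop in $Y_{i+1}$, so it crosses each hyperplane of $Y_i$ an even number of times. Its second part only crosses hyperplanes whose labels commute with $s$ and differ from $s$.

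By minimality, for $a<c<b$ the first part crosses the orbit of $W_c$ exactly once. Hence the label of $W_c$ commutes with $s$. If the path traverses $e_a$ and $e_b$ with opposite signs, its label is not a reduced word, which is impossible for a geodesic. If the signs agree, the loop crosses the image of $W_a$ exactly once, which is also impossible.
\qed

\subsection{Homology above the middle dimension}

The next lemma is the only place where hyperbolic geometry enters this section, apart from the vanishing of $\ell^2$-Betti numbers. It starts from the familiar fact that the projection to a convex set contracts forms of large degree faster than volume grows.

\begin{lemma}\label{lem:inj}
Let $H<\Gamma$ be quasiconvex. There is a finite index subgroup $\Gamma_H<\Gamma$ containing $H$ such that the map
\[
H_j(H\cap L;\D(L))\longrightarrow H_j(L;\D(L))
\]
is injective for every $j\ge n/2$ and every finite index subgroup $L<\Gamma_H$.
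\end{lemma}

\pf Let $\Omega\subset\Hy^n$ be the closed $1$-neighbourhood of the convex hull of an $H$-orbit. Write $\Omega=HB$ with $B$ compact. Let $\mathcal H$ be the reduced $\ell^2$-cohomology of $H$ in degree $j$. By the $L^2$ de Rham theorem~\cite{dodziuk}, each class in $\mathcal H$ is represented by a smooth closed form $\omega$, defined near $\Omega$, with $\sum_{h\in H}\sup_{hB}|\omega|^2<\infty$.

Let $\pi\colon\Hy^n\to\Omega$ be the nearest point projection. At distance $r$ from $\Omega$ its derivative has norm at most $1/\cosh r$. The points within distance $r+1$ of $\Omega$ that project into $hB$ have total volume $O(e^{(n-1)r})$. Since $2j>n-1$, we get
\[
\int_{\Hy^n}|\pi^*\omega|^2\le C\sum_{h\in H}\sup_{hB}|\omega|^2\sum_{r\ge0}e^{(n-1-2j)r}<\infty.
\]
So $\pi^*\omega$ is a weakly closed $L^2$ form on $\Hy^n$ that extends $\omega|_\Omega$.

Choose finite index subgroups $\Gamma_1\ge\Gamma_2\ge\cdots$ with intersection $H$. In reduced cohomology with coefficients in $\ell^2(\Gamma_l)$, restriction from $\Gamma_l$ to $H$ takes values in
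\[
\bigoplus_{g\in\Gamma_l/H}g\mathcal H.
\]
It is given by restricting forms to the translates $g\Omega$. Let $P_l$ be the orthogonal projection onto the closure of its image.

The translates $g\Omega$, $g\in\Gamma/H$, have bounded multiplicity, and each nontrivial coset $gH$ eventually leaves $\Gamma_l$. So the $L^2$ norm of $\pi^*\omega$ on the translates other than $\Omega$ tends to zero. Hence $P_l\xi-\xi\to0$ for every $\xi\in\mathcal H$.

The von Neumann dimension of the image is $\sum_a\langle P_l\xi_a,\xi_a\rangle$, for finitely many fixed vectors $\xi_a\in\mathcal H$ with $\sum_a\|\xi_a\|^2=b_j^{(2)}(H)$. It therefore converges to $b_j^{(2)}(H)$. It also equals the rank of
\[
H_j(H;\D(\Gamma_l))\to H_j(\Gamma_l;\D(\Gamma_l)),
\]
which is an integer. So this map is injective for large $l$ and all $j\ge n/2$. Take $\Gamma_H=\Gamma_l$.

Finally, let $L<\Gamma_H$ have finite index. By Shapiro's lemma and the double coset formula, the map in the statement is the restriction of this injective map to a direct summand.
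\qed

We now fix $G$. Apply Lemma~\ref{lem:inj} to one stabilizer $H$ for each $\Gamma$-orbit of hyperplanes, and let $G$ be a finite index normal subgroup of $\Gamma$ contained in all the groups $\Gamma_H$. Equip $G$ with the tower of Lemma~\ref{lem:tower}.

\begin{lemma}\label{lem:wall}
Let $W$ be a hyperplane of $Y_i$ with $\chi_W\ne0$, and let $N=\ker(\chi_W)$. Then $b_j^{(2)}(N;\Q)=0$ for $j\le k-1$.
\end{lemma}

\pf The group $G_i$ is an HNN extension, with stable letter $t$, edge group $H=\pi_1(W)$ and vertex group $P=\pi_1(Y_i\setminus W)\le N$. The ring $R=\D(N)[t^{\pm1}]$ is a principal ideal domain with division ring of fractions $\D(G_i)$. We have $H_j(G_i;R)=H_j(N;\D(N))$.

We first show that $H_j(G_i;R)$ is torsion-free for $j\ge n/2$. Consider the Mayer--Vietoris sequence
\[
H_j(H;R)\xrightarrow{\ \alpha-t\beta\ }H_j(P;R)\longrightarrow H_j(G_i;R)\longrightarrow H_{j-1}(H;R).
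\]
The homology modules of $H$ and $P$ are free, since they are extended from $\D(N)$. So it suffices to show that the cokernel $U$ of $\alpha-t\beta$ is torsion-free.

By Lemma~\ref{lem:inj}, the map $H_j(H;R)\to U$ induced by $\alpha$ is injective. Its cokernel is the quotient of $H_j(P;R)$ by the images of $\alpha$ and $\beta$. Both images are extended from subspaces of $H_j(P;\D(N))$, so this quotient is free. Hence $U$ is free.

By the universal coefficient theorem and Poincar\'e duality, $H_j(G_i;R)$ has nonzero torsion if and only if $H_{n-1-j}(G_i;R)$ does. If $j\le k-1$, then $n-1-j\ge n/2$, so $H_j(G_i;R)$ is torsion-free. Its rank is $b_j^{(2)}(G_i)=0$. Therefore it vanishes.
\qed

\subsection{Passing to linear combinations}

We finish with a growth count, in the spirit of the dimension theory of Brookes and Groves~\cite{bg}.

\medskip
\noindent{\it Proof of Theorem~\ref{thm:geo}.} Fix $i$ and $j\le k-1$. Put $\D_0=\D(K_i)$ and $U=H_j(G_i;\D_0*A_i)$. Let $\varphi\in V_i$ be nonzero and rational, and let $B_\varphi$ be its kernel in $A_i$. Ore localization is exact. So $b_j^{(2)}(\ker(\varphi);\Q)=0$ if and only if every $x\in U$ is killed by a nonzero element of $\D_0*B_\varphi$.

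Choose hyperplane classes $\chi_1,\dots,\chi_r$ that form a basis of $V_i$. Choose $a_1,\dots,a_r\in A_i$ such that $\chi_l(a_s)\ne0$ exactly when $l=s$. They generate a finite index subgroup $A'$.

Fix $x\in U$. By Lemma~\ref{lem:wall}, its annihilator in $\D_0*B_{\chi_s}$ is nonzero for each $s$. This domain is free of finite rank over the Ore domain $\D_0*(B_{\chi_s}\cap A')$, so the annihilator meets that subring nontrivially. Thus $x$ is killed by a nonzero polynomial $F_s$ in the variables $a_l$ with $l\ne s$.

Order the monomials by degree and then lexicographically. The $\D_0$-span of the elements $a^\nu x$, with $\nu\in\mathbb N^r$ of degree at most $L$, is spanned by those for which $a^\nu$ is divisible by none of the leading monomials of the $F_s$. If every exponent of $\nu$ except possibly the $s$-th is large, then $a^\nu$ is divisible by the leading monomial of $F_s$. So the remaining monomials have at least two bounded exponents, and the span has dimension $O(L^{r-2})$. For $r=1$ it is zero.

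On the other hand, the ball of radius $L$ in $A'$ contains at least $cL^{r-1}$ elements $b$ of $B_\varphi$, for some $c>0$. Left multiplication by a group element moves this ball into the positive cone and preserves linear dependence over $\D_0$. So for large $L$ the elements $bx$ are linearly dependent. Hence $x$ is killed by a nonzero element of $\D_0*B_\varphi$.
\qed

\section{Virtual fibrations}\label{sec:end}

We use the following result of Chen~\cite[Theorem 1.1]{chen}: if a finite-volume hyperbolic $n$-manifold has virtually RFRS fundamental group, then its $j$-th $\ell^2$-Betti number over any field vanishes unless $2j=n$.

\medskip
\noindent{\it Proof of Theorem~\ref{thm:main}.} Take the group $G$ and the tower given by Theorem~\ref{thm:geo}. By Chen's theorem, the hypotheses of Theorem~\ref{thm:alg} hold with $m=k-1$.

If $n$ is odd, we first choose a suitable starting direction. By Corollary~\ref{cor:exp} there is $\varphi$ such that $\pm\varphi$ are $\Q$-good in all degrees. We take $C_*$ to be a finite resolution here. Truncating the two contractions gives identities as in (a) in the proof of Proposition~\ref{prop:div}. These identities show that $\pm\varphi$, and all close refinements, are $\F_p$-good in all degrees for every prime $p$ outside a finite set. The remaining primes are handled by Chen's theorem and finitely many further applications of Corollary~\ref{cor:exp}.

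The proof of Theorem~\ref{thm:alg} now gives a refinement $(i,\chi)$ such that $\pm\chi$ are $\Z$-good in degrees at most $k-1$. Replace $G$ by $G_i$, and rescale $\chi$ so that it maps onto $\Z$. This proves (1) and (3). Statement (2) holds for every such $\chi$, because $b_k^{(2)}(G)\ne0$; see~\cite[Section 3.1]{limp}.

It remains to prove (4). The contraction for $\chi$ shows that the integral Novikov complex is homotopy equivalent to a complex of finitely generated projective modules in degrees at least $k$. The contraction for $-\chi$, together with Poincar\'e duality, shows that we can also take these degrees to be at most $n-k$. For even $n$ this proves (4). For odd $n$ we are left with a single map $P_{k+1}\to P_k$ of projective modules. It becomes an isomorphism over $\widehat{\Q G}^{\chi}$, which contains $\widehat{\Z G}^{\chi}$, so it is injective. The same argument applies to $-\chi$.
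\qed

\begin{rem}
For even $n$, the kernel in Theorem~\ref{thm:main} answers Question~\ref{q} as soon as it is finitely presented. For odd $n$, the only remaining homological obstruction to fibering is the cokernel of the map $P_{k+1}\to P_k$, for $\pm\chi$. Our method does not reach it. The estimate in Lemma~\ref{lem:inj} fails exactly when $2j=n-1$. The second hypothesis of Theorem~\ref{thm:alg} is already false in degree $k$ for a fibered $3$-manifold, whose fiber has nonzero first $\ell^2$-Betti number.
\end{rem}

\end{document}
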